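# Infinitely many smooth self-similar finite-time blowups of the generalized Constantin–Lax–Majda model for all $a<0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $a<0$ the generalized Constantin–Lax–Majda model has infinitely many exact self-similar blowup solutions with $C^\infty$ profiles and pairwise different scaling exponents. The exponents converge to $1-a$ at an explicit geometric rate, alternately from above and from below. The profiles are built by gluing a small traveling wave into a singular steady state. Each of them is attained asymptotically from $C_c^\infty$ initial data. The proofs use no computer assistance.

## 1. Introduction

### 1.1. Self-similar blowups of the generalized Constantin–Lax–Majda model

This paper concerns the generalized Constantin–Lax–Majda (gCLM) equation on the real line,
$$\omega_t+au\omega_x=u_x\omega,\qquad u_x=H\omega=\frac1\pi\,\mathrm{P.V.}\!\int\frac{\omega(y)}{x-y}\,dy,\qquad u(0,t)=0.\tag{1.1}$$
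The last condition only fixes a frame. The family was introduced in [OSW] to imitate the competition between advection and vortex stretching in the 3D Euler equations. It contains the model of [CLM] ($a=0$), the De Gregorio model ($a=1$), and the derivative of the Córdoba–Córdoba–Fontelos (CCF) equation [CCF] ($a=-1$).

An exact self-similar blowup is a solution $\omega=(T-t)^{-1}\bar\Omega\big(x/(T-t)^c\big)$. Its profile satisfies
$$(cX+a\bar U)\bar\Omega'=(\bar U'-1)\bar\Omega,\qquad \bar U'=H\bar\Omega,\qquad \bar U(0)=0.\tag{1.2}$$

Self-similarity underlies the Euler singularities of Elgindi [E] and of Chen and Hou [CH]. It is therefore a basic question how many smooth profiles an equation of this type has, and which exponents occur. Smoothness is what makes the question rigid, since Hölder profiles come in continuous families [EJ]. The computations of Wang et al. [W1] suggest infinite sequences of smooth profiles for the Boussinesq and porous media equations. For the CCF equation three smooth profiles have been found numerically [EF, W1], and a search for a fourth was inconclusive [W2].

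On the rigorous side, Huang, Qin, Wang and Wei [HQWW] constructed one odd profile for each $a\le1$. Huang and Li [HL] showed that it is reached from $C_c^\infty$ data. See [HQS] for recent work on the circle and on $a>1$. For $a=1$ there are infinitely many compactly supported profiles, all with the same exponent [HTW1]. For $a<0$, we know of no proof that more than one smooth profile exists. In this range Huang, Tong and Wang [HTW2] constructed singular profiles and traveling waves. They also observed numerically blowups that look singular on an outer scale and like a traveling wave on an inner one.

Our main result gives an infinite sequence of smooth profiles for every $a<0$. Put
$$\rho=\frac1{1-a},\qquad \sigma=1-\rho,\qquad \kappa=\rho\cot\frac{\pi\rho}2,$$
and let $\mu>0$ be the solution of $\mu\tanh(\pi\mu/2)=\kappa$.

**Theorem 1.1.** *Let $a<0$. For every sufficiently large integer $n$, equation (1.2) has a solution $(\bar\Omega_n,c_n)$ with $\bar\Omega_n\in C^\infty(\mathbb R)$ and the following properties.*

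1. *$\bar\Omega_n$ has no zeros, $|X|^{1/c_n}\bar\Omega_n$ has nonzero limits at $\pm\infty$, and $\inf_{X\neq0}(c_nX+a\bar U_n)/X>0$.*
2. *For a constant $C\ne0$,*
$$c_n=1-a+(-1)^n\big(C+o(1)\big)e^{-n\pi\sigma/\mu}.$$
3. *There are $\delta_n\asymp e^{-n\pi/\mu}$ such that $a\bar\Omega_n(X)=(1+o(1))\,\delta_n^{-\rho}\,w\big((X-1)/\delta_n\big)$ uniformly on bounded sets. Here $w$ is the traveling wave of Proposition 2.1.*

The idea is as follows. A homogeneous steady state of (1.1) is also a singular solution of (1.2), with $c=1-a$. We replace its singularity by a traveling wave of width $\delta$. The wave approaches the homogeneous state with oscillations in $\log|x|$, so it forces the outer region with amplitude $\delta^\sigma$ and phase $\mu\log\delta$. The response has two components: a shift of the exponent, and an obstruction to solving (1.2). We show that this pair spirals around zero as $\delta\to0$, so the obstruction vanishes infinitely often.

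Matching with an oscillatory tail is classical for ODE profiles of semilinear equations [L, B, CRS]. Here the problem is nonlocal, the exponent is unknown, and the profile must be smooth across a stagnation point. The main new ingredient is Lemma 3.2. The Mellin transform turns the outer problem into a difference equation, and a quadratic expression in its solution is periodic. Liouville's theorem then gives all the outer nondegeneracy that we need.

### 1.2. Asymptotically self-similar blowups from compactly supported data

All these exponents occur for $C_c^\infty$ data. The proof allows a dissipative term, with $\Lambda=(-\partial_x^2)^{1/2}$:
$$\omega_t+au\omega_x=u_x\omega-\nu\Lambda^\gamma\omega.\tag{1.3}$$

**Theorem 1.2.** *Let $a<0$, let $n$ be large, and let $\nu\ge0$ and $0<\gamma<1/c_n$. There are $R,\eta>0$ and a smooth solution of (1.3) on $[0,1)$ with $C_c^\infty$ initial datum such that*
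$$\big\|(1-t)\,\omega\big(R(1-t)^{c_n}\,\cdot\,,t\big)-\bar\Omega_n\big\|_{W^{1,\infty}}\lesssim(1-t)^\eta .$$

Since $c_n<1-a$ for every other $n$, some orders $\gamma>1/(1-a)$ are included. The proof adapts the finite-codimensional stability argument of [HL].

We remark that our profiles are not odd, so they differ from those computed in [EF, W1]. For each $n$ the ratio of the two scales is constant in time, whereas it diverges in the scenario of [HTW2]. We do not determine the number of unstable directions.

### 1.3. Organization of the paper

Section 2 introduces the singular state and the traveling wave. Section 3 contains the linear theory. Theorem 1.1 is proved in Section 4 and Theorem 1.2 in Section 5. Appendix A contains two auxiliary lemmas, and Appendix B proves the properties of the traveling wave.

## 2. Dynamic rescaling formulation and steady states of the gCLM model

### 2.1. Dynamic rescaling formulation

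Let $k=-1/a>0$, so that $k\sigma=\rho$. Set $a\omega=(1-t)^{-1}W(y,s)$, where $y=x/(R(1-t)^c)$ and $s=-\log(1-t)$. Then (1.3) becomes
$$W_s+(cy+U)W_y+(1+kU_y)W+\nu R^{-\gamma}e^{-(1-c\gamma)s}\Lambda^\gamma W=0,\qquad U=\int_0^yHW.\tag{2.1}$$
We will find $\Omega>0$, a primitive $U$ of $H\Omega$, and $c,\ell>0$ such that
$$(cx+U)\Omega'+(\ell+kU')\Omega=0,\qquad c=U(-1).\tag{2.2}$$
Then $\bar\Omega(X)=(a\ell)^{-1}\Omega(X-1)$ solves (1.2) with exponent $c/\ell$.

### 2.2. The singular steady state

For $0<\operatorname{Re}p<1$,
$$H(|x|^{p-1})=\cot\tfrac{\pi p}2\,\operatorname{sgn}(x)|x|^{p-1},\qquad H(\operatorname{sgn}(x)|x|^{p-1})=-\tan\tfrac{\pi p}2\,|x|^{p-1}.\tag{2.3}$$
Hence
$$v_0=\rho^{-1}|x|^\sigma,\qquad w_0=\rho^{-1}\sigma\tan\tfrac{\pi\sigma}2\,|x|^{-\rho}$$
satisfy $v_0'=Hw_0$ and $v_0w_0'+kv_0'w_0=0$. By homogeneity they solve (2.2) on $x\neq0$, with $c=1/\rho$ and $\ell=1$.

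Write $L^2_m=L^2(|x|^{-2m-1}dx)$. We use the Mellin transform
$$\hat f(p)=\int_0^\infty(f_{\rm even},f_{\rm odd})\,x^{\sigma-p-1}dx,$$
which identifies $L^2_m$ with $L^2$ of the line $\operatorname{Re}p=m+\sigma$. Let
$$K_0\phi=\frac k{v_0}\int_0^xH(w_0\phi).$$
By (2.3), for $-\sigma<m<\rho$ the operator $I+K_0$ acts on even and on odd functions in $L^2_m$ as the multipliers
$$J_+(p)=1+\kappa\frac{\cot(\pi p/2)}p,\qquad J_-(p)=1-\kappa\frac{\tan(\pi p/2)}p .$$
Both are even and tend to $1$ as $|\operatorname{Im}p|\to\infty$. Their partial fraction expansions in $p^2$ show that their zeros are simple and have real $p^2$. Thus, in the strip $|\operatorname{Re}p|<1$:

- $J_+$ has a double pole at $0$ and vanishes only at $\pm i\mu$;
- $J_-$ has no pole and vanishes only at $\pm\rho$.

Since $\operatorname{Re}\cot(\pi p/2)>0$ for $0<\operatorname{Re}p<1$, Plancherel's theorem also gives
$$\int_0^\infty x^{1-2s}f\,Hf\,dx\ge0\qquad\text{for real even }f\in L^2_{s-1},\quad 0<s<1.\tag{2.4}$$

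### 2.3. The traveling wave

Let $S^m$ be the class of smooth functions with $f^{(i)}=O(\langle x\rangle^{m-i+\epsilon})$ for all $i\geq0$ and $\epsilon>0$. We write $f=g+S^m$ if $f-g$ agrees with such a function for large $|x|$. Throughout, $\chi$ is a smooth even function that vanishes near $0$ and equals $1$ for $|x|\ge1$.

**Proposition 2.1.** *There are smooth, even, positive functions $v,w$ with*
$$v'=Hw,\qquad wv^k=w_0v_0^k,\qquad v'>0\text{ on }(0,\infty),\qquad \frac v{v_0},\ \frac w{w_0}=1+S^{-\sigma}.$$
*The functions $\Phi_0=\rho+xw'/w$ and $\Gamma=\int_0^xw\Phi_0$ satisfy, for some $A_0,A'\in\mathbb C$,*
$$\Phi_0=\operatorname{Re}\big(A_0|x|^{i\mu-\sigma}\big)+S^{-2\sigma},\qquad \Gamma(x)=\operatorname{Re}(A'x^{i\mu})+o(1)\quad(x\to+\infty).\tag{2.5}$$
*If $A_0=0$, then $v\Phi_0$ and $\Gamma$ belong to $S^{-1}$.*

Here $w_0v_0^k$ is a constant, so $vw'+kv'w=0$. Existence of traveling waves is due to [HTW2]. Appendix B gives a self-contained proof that includes (2.5). We show in Corollary 3.4 that $A_0\ne0$.

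## 3. Linear analysis around the approximate profile

For $\delta>0$ put $v_\delta=\delta^\sigma v(x/\delta)$ and $w_\delta=\delta^{-\rho}w(x/\delta)$. For $\delta\ge0$ define
$$V_\delta=v_\delta(-1)x+v_\delta,\qquad K_\delta\phi=\frac k{v_\delta}\int_0^xH(w_\delta\phi),\qquad T_\delta\phi=V_\delta\phi'+v_\delta(K_\delta\phi)'.$$
For small $\delta>0$, $V_\delta$ vanishes only at $-1$, and $V_\delta'(-1)=1+o(1)$. The outer limit of $T_\delta$ is $T_0$. Its inner limit, on the scale $\delta$, is
$$T_{\rm in}\phi=v\,(\phi+K_1\phi)'.$$

### 3.1. Choice of singular weights

Let $N=\lceil\sigma/\rho\rceil$ and $q_0=N\rho-\sigma\in[0,\rho)$. Fix $q$ with
$$q_0<q<(q_0+\rho)/2.\tag{3.1}$$
Then $p_1:=q+\sigma$ satisfies $\max(\rho,\sigma)<p_1<1$. With $r=(x^2+\delta^2)^{1/2}$, set
$$\|f\|_s^2=\sum_{i\le s}\int|r^if^{(i)}|^2r^{-2q-1}dx,\qquad \|f\|_Y=\big\|(r/\langle x\rangle)^\rho f\big\|_1,\qquad \|\phi\|_X=\|\phi\|_1+\|V_\delta\phi'\|_Y .$$
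These norms define real spaces $X_\delta$ and $Y_\delta$. Away from $x=-1$, the norm $\|\cdot\|_X$ is equivalent to $\|\cdot\|_2$. The spaces $X_{\rm in}$ and $Y_{\rm in}$ have the norms $\|\phi\|_2$ and $\|\langle x\rangle^\rho f\|_1$, taken with $\delta=1$. In $X_{\rm in}$, and in $X_\delta$ for $\delta>0$, we impose
$$\phi(0)=\phi'(0)=0 .$$

The weights $r^{1-2p_1}$ are uniformly in $A_2$, and $x^iHf^{(i)}=H(x^if^{(i)})$. Together with the Hardy and Sobolev inequalities, this gives, uniformly in $\delta$,
$$\|K_\delta\phi\|_{s+1}\lesssim\|\phi\|_s,\qquad |f|\lesssim r^q\|f\|_1.\tag{3.2}$$
In particular $T_\delta:X_\delta\to Y_\delta$ is uniformly bounded. Iterating (3.2) also shows that
$$\phi\in X_{\rm in},\quad T_{\rm in}\phi\in S^m,\quad m<q-\rho\qquad\Longrightarrow\qquad\phi\in S^q.\tag{3.3}$$

### 3.2. The inner problem

**Lemma 3.1.** *$T_{\rm in}$ is injective on $X_{\rm in}$.*

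*Proof.* Let $T_{\rm in}\phi=0$. The constant $\phi+K_1\phi$ vanishes at $0$, so it is zero. Put $\psi=-v\phi/k$ and $P=kw/v$. Then
$$\psi'=-H(P\psi),\qquad\psi(0)=\psi'(0)=0.$$
The even and odd parts decouple.

Suppose $\psi$ is even. Repeated use of Lemma A.1(a),(b) gives $\psi\in S^0$. By (2.4) with $s=1/2$,
$$0\le\int_0^\infty P\psi\,H(P\psi)=-\int_0^\infty P\psi\psi'=\frac12\int_0^\infty P'\psi^2 .$$
As $P'<0$, we get $\psi=0$. This is the argument of [FLS, AL].

Suppose $\psi$ is odd. Lemma A.1(a),(b) give $\psi=Bx^\rho+S^q$ for $x>0$, and we may assume $B\ge0$. Both $\psi$ and $v'>0$ are fixed by the positive operator
$$\mathcal Gf(x)=\frac1\pi\int_0^\infty\log\Big|\frac{x+y}{x-y}\Big|P(y)f(y)\,dy,$$
which is symmetric for the measure $P\,dx$. The negative part of $\psi$ satisfies $\psi_-\le\mathcal G\psi_-$. The two sides have the same integral against $Pv'$, and it is finite because $q<\rho$. Hence $\psi_\pm=\mathcal G\psi_\pm$. The logarithm is at least $2x/y$ for $x<y$, so $\psi'(0)=0$ forces $\int_0^\infty P\psi_\pm\,dy/y=0$. ∎

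### 3.3. The outer problem

**Lemma 3.2.** *Let $\phi\in X_0$, $\ell_1,\ell_2\in\mathbb R$ and $A\in\mathbb C$ satisfy*
$$T_0\phi=\ell_1+\ell_2\operatorname{sgn}(x)+\operatorname{sgn}(x)^N\operatorname{Re}\big(A|x|^{q_0+i\mu}\big).\tag{3.4}$$

1. *If $A=0$, then $\ell_1=\ell_2=0$ and $\phi=0$.*
2. *If $\ell_1=\ell_2=0$, then $A=0$.*

*Proof. Step 1: a difference equation.* Let $f=x\phi'\in L^2_q$, and let $F$ be $\rho$ times the right side of (3.4). Then
$$f+Df=F,\qquad Df=\operatorname{sgn}(x)|x|^{-\rho}(I+K_0)f .$$
On the Mellin side, $D$ maps $\hat f(p)$ to $M(p+\rho)\hat f(p+\rho)$, where $M=\begin{pmatrix}0&J_-\\J_+&0\end{pmatrix}$.

Split $f=f_0+f_\infty$ and $F=F_0+F_\infty$ into their parts on $|x|<1$ and $|x|>1$. Put
$$G=f_0+Df_0-F_0=F_\infty-f_\infty-Df_\infty .$$
We have $G=Df_0$ on $|x|>1$ and $G=-Df_\infty$ on $|x|<1$. So $\hat G$ is holomorphic for $-\rho<\operatorname{Re}p<\sigma$. For $-\rho<\operatorname{Re}p<p_1-\rho$,
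$$\hat f_0(p)+M(p+\rho)\hat f_0(p+\rho)=\hat F_0(p)+\hat G(p).$$
Since $M$ is invertible for $p_1\le\operatorname{Re}p<1$, this continues $\hat f_0$ holomorphically to $\operatorname{Re}p<1$.

Next, $f_\infty=F_\infty-1_{|x|>1}Df$. So $\hat f_\infty$ continues to $\operatorname{Re}p>p_1-\rho$, with exactly the poles of $\hat F_\infty$. For $p_1-\rho<\operatorname{Re}p<\sigma$,
$$\hat f_\infty(p)+M(p+\rho)\hat f_\infty(p+\rho)=\hat F_\infty(p)-\hat G(p).$$
Since $F$ is a sum of powers, $\hat F_0+\hat F_\infty=0$. Hence $(E,O):=\hat f_0+\hat f_\infty$ satisfies
$$E(p)=-J_-(p+\rho)O(p+\rho),\qquad O(p)=-J_+(p+\rho)E(p+\rho).\tag{3.5}$$

These relations continue $E,O$ to $-\rho<\operatorname{Re}p<1$. There the following hold.

- By the Riemann–Lebesgue lemma, $E,O\to0$ as $|\operatorname{Im}p|\to\infty$, uniformly on closed substrips.
- All poles are simple. The real ones lie in $\sigma+\rho\mathbb Z$, and they are absent if $\ell_1=\ell_2=0$. The residue at $\sigma$ is $\rho(\ell_1,\ell_2)$.
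- The other poles lie at $n\rho\pm i\mu$ with $0\le n\le N$, in $E$ for even $n$ and in $O$ for odd $n$. They are present if and only if $A\neq0$.

*Step 2: a periodic quadratic expression.* For $|\operatorname{Re}p|<\rho$ define the even functions
$$\mathcal R(p)=J_+(p)E(p)E(-p),\qquad \mathcal S(p)=J_-(p)O(p)O(-p).$$
By (3.5), $\mathcal R(p)=-O(p-\rho)E(-p)=\mathcal S(p-\rho)$ for $0<\operatorname{Re}p<\rho$. Thus $\mathcal R$ extends to an even, $2\rho$-periodic meromorphic function with $\mathcal R(p+\rho)=\mathcal S(p)$. It tends to zero at $\pm i\infty$. So it is a rational function of $\zeta=\cos(\pi p/\rho)$ that vanishes at $\zeta=\infty$.

Since $f$ is real, for large real $t$ we have
$$\mathcal R(it)=J_+(it)|E(it)|^2\ge0,\qquad \mathcal R(it+\rho)=J_-(it)|O(it)|^2\ge0 .$$
These two points have opposite values of $\zeta$. The coefficient of $1/\zeta$ must therefore vanish:
$$\zeta^2\,\mathcal R\ \text{ is bounded as }\zeta\to\infty.\tag{3.6}$$

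The double pole of $J_+$ at $0$ is cancelled by the factors $J_-(\rho\pm p)$ in $E(\pm p)$. So the order of a real pole $p$ of $\mathcal R$ is at most the number of signs for which $\pm p\in\sigma+\rho\mathbb Z$. In other words, $\big(\zeta^2-\cos^2(\pi\sigma/\rho)\big)\mathcal R$ has no real poles in $p$.

If $A=0$, this product is constant by (3.6). It vanishes at $p=i\mu$, so $\mathcal R=0$ and $E=O=0$. Hence $\ell_1=\ell_2=0$. Mellin inversion on $\operatorname{Re}p=p_1$ gives $f=0$, and then $\phi=0$ because $q>0$.

If $\ell_1=\ell_2=0$, the only possible pole of $\mathcal R$ is a simple one at $\zeta=\cosh(\pi\mu/\rho)$. Again (3.6) gives $\mathcal R=0$. So $E=O=0$ and $A=0$. ∎

### 3.4. Uniform invertibility

Let $\delta_n\to0$ and let $\phi_n$ be bounded in $X_{\delta_n}$. Along a subsequence, $\phi_n$ has a locally weak *outer limit* in $X_0$. Likewise $\delta_n^{-q}\phi_n(\delta_n\,\cdot)$ has a locally weak *inner limit* in $X_{\rm in}$. The nonlocal terms pass to both limits, because the arguments of $H$ are bounded in the fixed space $L^2(\langle x\rangle^{1-2p_1})$.

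**Proposition 3.3.** *For small $\delta>0$, the map*
$$\mathcal A_\delta(\phi,\ell_1,\ell_2)=T_\delta\phi-\ell_1-\ell_2\,x/r$$
*is an isomorphism from $X_\delta\times\mathbb R^2$ onto $Y_\delta$, with uniformly bounded inverse.*

*Proof.* Suppose that $\delta\to0$ along a sequence, and that there are unit vectors $(\phi,\ell_1,\ell_2)$ whose images tend to zero. By Lemma 3.2(1), $\ell_1,\ell_2\to0$ and the outer limit vanishes. By Lemma 3.1, the inner limit vanishes. Consider the functions $\phi$, $K_\delta\phi$, $r(K_\delta\phi)'$ and, away from $-1$, $r\phi'$. By Rellich's theorem,
$$\text{each of them, multiplied by }\min(r,1/r)^\epsilon\text{ or by }(\delta/r)^\epsilon,\text{ tends to zero in }\|\cdot\|_0.\tag{3.7}$$
We deduce that $\|\phi\|_X\to0$, which is a contradiction.

*Near $x=-1$.* Let $\theta$ be a cutoff that decreases away from $-1$ and is supported where $V_\delta'\ge1/2$. Differentiate $T_\delta\phi$ and test against $\theta^2\phi'$:
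$$\int\big(\tfrac12V_\delta'\theta^2-V_\delta\theta\theta'\big)\phi'^2+k\int\theta^2\phi'\,H\big((w_\delta\phi)'\big)=o(1).$$
After symmetrization, the top-order local part of the second integral has a bounded kernel. Its other parts are compact as well, so the integral tends to zero. Since $V_\delta\theta\theta'\le0$, we get $\phi'\to0$ in $L^2$ near $-1$.

*The rest of $|x|\ge1/4$.* Here $r\phi'=(r/V_\delta)\big(T_\delta\phi-v_\delta(K_\delta\phi)'\big)\to0$ in $\|\cdot\|_0$, by (3.7). Hardy's inequality gives the same for $\phi$.

*The region $|x|\leq1/4$.* Let $j=\phi+K_\delta\phi$. Then $j(0)=0$ and $v_\delta j'=T_\delta\phi-v_\delta(-1)x\phi'$. By (3.7) and Hardy's inequality, $j\to0$ in $\|\cdot\|_0$ on $|x|\le1/2$. The same holds on $|x|\ge1/2$. Indeed, there $K_\delta(1_{|x|<1/4}\phi)$ tends to zero pointwise and is $O(|x|^{-\sigma}\log(2+|x|))$. Now
$$(I+K_0)\phi=j+K_0\big((1-w_\delta/w_0)\phi\big)+(v_\delta/v_0-1)K_\delta\phi .$$
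The right side tends to zero in $L^2_q$. On $|x|\ge\delta$ we use (3.7). On $|x|<\delta$ we rescale and use dominated convergence, since $|\phi|+|K_\delta\phi|\lesssim\delta^{q-1}|x|$. The multipliers $J_\pm$ do not vanish on $\operatorname{Re}p=p_1$, so $\|\phi\|_0\to0$.

Now (3.2), the equation and the estimate near $-1$ give $\|\phi\|_1\to0$. Using (3.2) and the equation once more gives $\|\phi\|_X\to0$. This proves the uniform lower bound.

It remains to compute the index. Fix $\delta$ and drop the two constraints at $0$. For $0\le t\le1$ consider
$$\phi\mapsto V_\delta\phi'+(1-t)\phi+t\,v_\delta(K_\delta\phi)'.$$
The first two estimates above apply to these operators, and the second now applies through $x=0$. So they are semi-Fredholm. At $t=0$ the operator is injective, since nonzero homogeneous solutions are unbounded at $-1$. It is also onto: for $f\in C_c^\infty$ a preimage is $\int_0^\infty e^{-s}f\circ\Xi_{-s}\,ds$, where $\Xi$ is the flow of $V_\delta$. Hence the index is zero. The two constraints are balanced by the two parameters. ∎

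**Corollary 3.4.** *$T_{\rm in}:X_{\rm in}\to Y_{\rm in}$ is an isomorphism, and $A_0\ne0$.*

*Proof.* Given $f\in Y_{\rm in}$, apply $\mathcal A_\delta^{-1}$ to $\delta^{q-\rho}f(\cdot/\delta)$. The inner limit solves $T_{\rm in}\phi=f$. In particular, every $j\in C_c^\infty(\mathbb R\setminus\{0\})$ equals $\phi+K_1\phi$ for some $\phi\in X_{\rm in}$.

Suppose $A_0=0$. The function $\Psi=xv'-\sigma v=-v\Phi_0/k$ satisfies $\Psi'=H\Gamma'$. As $\Psi,\Gamma\in S^{-1}$, we have $\Psi=H\Gamma$. Therefore
$$\int\Psi w\,j=\int\Psi w\phi-\int\Gamma'\int_0^xH(w\phi)=\int(H\Gamma)\,w\phi+\int\Gamma\,H(w\phi)=0$$
for all such $j$. This contradicts $\Psi(0)\neq0$. ∎

## 4. Construction of the self-similar profiles

### 4.1. Solving the profile equation up to one obstruction

Put $\Omega=w_\delta e^\phi$, $h=K_\delta(e^\phi-1)$ and $U=v_\delta(1+h/k)$, so that $U'=H\Omega$. Define
$$\mathcal N(\phi,c)=(cx+U)\frac{\Omega'}\Omega+kU'+\rho c=(cx+U)\phi'+v_\delta h'+c\,\Phi_0(x/\delta).$$
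We solve
$$\mathcal N(\phi,c)=\ell_1+\ell_2\,x/r,\qquad c=U(-1).\tag{4.1}$$
When $\ell_2=0$, this is (2.2) with $\ell=\rho c-\ell_1$.

Let $X^+$ and $Y^+$ be obtained by adding $\sup_{|x|\ge2}|x\phi'|$ and $\sup_{|x|\ge2}|f|$ to the respective norms. By (3.2), $|v_\delta(K_\delta\phi)'|\lesssim r^{q-\rho}\|\phi\|_1$. So Proposition 3.3 holds in these spaces too. We record the scaling bounds
$$\|f(\cdot/\delta)\|_X\lesssim\|f(\cdot/\delta)\|_2\lesssim\delta^{-q}\|f\|_{X_{\rm in}},\qquad \|\delta^{-\rho}f(\cdot/\delta)\|_{Y^+}\lesssim\delta^{-q}\|f\|_{Y_{\rm in}}.\tag{4.2}$$

**Lemma 4.1.** *For small $\delta>0$, (4.1) has a solution, continuous in $\delta$, with $\|\phi\|_{X^+}+|\ell_1|+|\ell_2|\lesssim\delta^{\rho-q}$. Moreover $V:=cx+U=V_\delta\,(1+O(\delta^{\rho-q}))$.*

*Proof.* The equation reads
$$\mathcal A_\delta(\phi,\ell_1,\ell_2)=-c\,\Phi_0(x/\delta)-(V-V_\delta)\phi'-v_\delta(h-K_\delta\phi)'.$$
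The first term is $O(\delta^{\rho-q})$ in $Y^+$, by (4.2).

For small $\phi$, the bound $|\phi|\lesssim\|\phi\|_{X^+}\log(2+|x|)$ gives $\|e^\phi-1-\phi\|_1\lesssim\|\phi\|_{X^+}^2$. By (3.2), the third term is quadratic.

The function $V-V_\delta=\big(v_\delta h+v_\delta(-1)h(-1)x\big)/k$ is locally in $H^2$ and vanishes at $-1$. Hence $(V-V_\delta)/V_\delta$ is a multiplier on $Y^+$ of norm $O(\|\phi\|_{X^+})$. So the second term is quadratic, with no loss of derivatives.

Differences obey the corresponding Lipschitz bounds, and the contraction principle applies. For $\delta$ in a compact interval the spaces coincide and the maps depend continuously on $\delta$. ∎

### 4.2. Inner correctors

We need $(\ell_1,\ell_2)$ up to $o(\delta^\sigma)$. In the variable $x/\delta$, and with $\varepsilon=c\delta^\rho$, the expression $\delta^\rho\mathcal N$ becomes
$$\mathcal N_{\rm in}(\phi)+\varepsilon(\Phi_0+x\phi'),\qquad \mathcal N_{\rm in}(\phi)=v(1+h/k)\phi'+vh',\qquad h=K_1(e^\phi-1).$$
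Expanding $\phi=\sum_{n\geq1}\varepsilon^n\phi_n$ and writing $\Phi_n=x\phi_n'$, we are led to
$$T_{\rm in}\phi_n=-\Phi_{n-1}-R_n.\tag{4.3}$$
Here $R_n$ is the coefficient of $\varepsilon^n$ in $\mathcal N_{\rm in}\big(\sum_{1\le i<n}\varepsilon^i\phi_i\big)$.

**Lemma 4.2.** *Let $0<\epsilon_0<\min(\sigma,\rho-q)$. For $1\le n\le N$, (4.3) has a solution $\phi_n\in X_{\rm in}$, and*
$$\Phi_n=\operatorname{sgn}(x)^n\operatorname{Re}\big(A_n|x|^{n\rho-\sigma+i\mu}\big)+S^{n\rho-\sigma-\epsilon_0},\qquad A_n\ne0.\tag{4.4}$$

*Proof.* Formula (4.4) holds for $n=0$. Assume it up to $n-1$, and note that $(n-1)\rho-\sigma<0$.

We have $R_1=0$. In general, $R_n$ is a combination of terms $v(K_1\Pi)'$ and $v(K_1\Pi)\phi_i'$, where $\Pi$ is a product of earlier correctors. Lemma A.1(c) gives $R_n\in S^{(n-2)\rho-\sigma}$. By Corollary 3.4 and (3.3), there is a solution $\phi_n\in X_{\rm in}\cap S^q$. By Lemma A.1(a),
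$$(I+K_0)\big(x(\chi\phi_n)'\big)=-\rho\operatorname{sgn}(x)^n\operatorname{Re}\big(A_{n-1}|x|^{n\rho-\sigma+i\mu}\big)+S^{n\rho-\sigma-\epsilon_0}.$$
Lemma A.1(b) now gives (4.4) with $A_n=-\rho A_{n-1}/J_{(-1)^n}(n\rho+i\mu)$, up to a term $B\operatorname{sgn}(x)|x|^{\rho-\sigma}$. For $n\ge2$ this term belongs to the remainder.

It remains to prove that $B=0$ when $n=1$. This reflects the conservation of $\int\omega$. Let $\phi\in S^m$ be odd, with $m<\rho-\sigma$, and let $j=\phi+K_1\phi$. Integrating by parts twice,
$$\int_0^\infty w\,T_{\rm in}\phi=\frac{k-1}2\int_{\mathbb R}wv'j=\frac{k-1}2\int_{\mathbb R}\big((Hw)\,w\phi+w\,H(w\phi)\big)=0.\tag{4.5}$$

Now let $\varphi_s=\chi\operatorname{sgn}(x)|x|^{s-\sigma}$ with $0<\operatorname{Re}s<1$. For $x>1$, the function $w\,T_{\rm in}\varphi_s$ equals $C_0(s-\sigma)J_-(s)x^{s-\rho-1}$, with $C_0>0$, plus an integrable function that is holomorphic in $s$. Hence, as $L\to\infty$,
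$$\int_0^Lw\,T_{\rm in}\varphi_s=C_0(s-\sigma)\frac{J_-(s)}{s-\rho}L^{s-\rho}+I(s)+o(1),$$
locally uniformly in $s$, with $I$ holomorphic. By (4.5), $I$ vanishes for $\operatorname{Re}s<\rho$, hence identically.

The function $\phi_1$ is odd. Up to a remainder covered by (4.5), it is a combination of $\varphi_{\rho\pm i\mu}$ and $\varphi_\sigma$, plus $B\varphi_\rho/(\rho-\sigma)$. When $\rho=\sigma$, the last term is replaced by $B\,\partial_s\varphi_s|_{s=\rho}$. In both cases
$$-\Gamma(L)=\int_0^Lw\,T_{\rm in}\phi_1=C_0J_-'(\rho)B+\operatorname{Re}(C'L^{i\mu})+o(1).$$
Since $J_-'(\rho)\ne0$, (2.5) gives $B=0$. ∎

### 4.3. Matching

**Proposition 4.3.** *There is a real-linear isomorphism $\mathcal M:\mathbb C\to\mathbb R^2$ such that*
$$(\ell_1,\ell_2)=\delta^\sigma\big(\mathcal M(\delta^{-i\mu})+o(1)\big)\qquad(\delta\to0).$$

*Proof.* Take $\phi$ and $c$ from Lemma 4.1, and let $\varepsilon=c\delta^\rho$. Put
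$$\phi_{\rm lo}=\sum_{1\le n<N}\varepsilon^n\phi_n(x/\delta),\qquad \phi_{\rm hi}=\varepsilon^N\phi_N(x/\delta).$$
The correctors with $n<N$ are bounded, and $\|\phi_{\rm lo}\|_{X^+}+\|\phi_{\rm lo}\|_2\lesssim\delta^{\rho-q}$. Taylor's formula in $Y_{\rm in}$, (4.3) and (4.2) give
$$\mathcal N(\phi_{\rm lo},c)=-\delta^{-\rho}\varepsilon^N(T_{\rm in}\phi_N)(x/\delta)+O(\delta^{(N+1)\rho-q})\quad\text{in }Y^+.\tag{4.6}$$

Let $U_{\rm lo},h_{\rm lo}$ be the functions $U,h$ associated with $\phi_{\rm lo}$. Then
$$\mathcal N(\phi,c)-\mathcal N(\phi_{\rm lo},c)=V(\phi-\phi_{\rm lo})'+(U-U_{\rm lo})\phi_{\rm lo}'+v_\delta(h-h_{\rm lo})'.$$
By the estimates in Lemma 4.1, this equals $T_\delta(\phi-\phi_{\rm lo})+O(\delta^{\rho-q}\|\phi-\phi_{\rm lo}\|_{X^+})$ in $Y^+$. Proposition 3.3 and (4.6) yield $\|\phi-\phi_{\rm lo}\|_{X^+}\lesssim\delta^{N\rho-q}$.

All errors are therefore $O(\delta^{(N+1)\rho-2q})$, which is $o(\delta^\sigma)$ by (3.1). Subtracting $T_\delta\phi_{\rm hi}$, we obtain
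$$\mathcal A_\delta(\phi-\phi_{\rm lo}-\phi_{\rm hi},\ell_1,\ell_2)=-v_\delta(-1)c^N\,\delta^{\sigma+q_0}\,\Phi_N(x/\delta)+o(\delta^\sigma)\quad\text{in }Y_\delta .$$
By (4.4), $\delta^{q_0}\Phi_N(x/\delta)$ is bounded in $Y_\delta$. So the argument of $\mathcal A_\delta$ is $O(\delta^\sigma)$.

Divide by $\delta^\sigma$ and take an outer limit along any sequence with $\delta^{-i\mu}\to z$. The limit solves (3.4) with $A=-\rho^{-N-1}A_Nz$. Every $z$ on the unit circle occurs, so (3.4) is solvable for every $A$. By Lemma 3.2(1), $(\ell_1,\ell_2)$ is a well-defined real-linear function of $A$. By Lemma 3.2(2), this function is injective. ∎

*Proof of Theorem 1.1.* By Proposition 4.3,
$$\ell_2=\delta^\sigma\big(C_1\sin(\mu\log\delta+\vartheta)+o(1)\big),\qquad C_1\ne0.$$
By continuity, $\ell_2$ vanishes at points $\delta_n=(C_2+o(1))e^{-n\pi/\mu}$, with $C_2>0$. Since $\mathcal M$ is injective, at these points $\ell_1=(-1)^n(C_3+o(1))\delta_n^\sigma$ with $C_3\ne0$. We obtain solutions of (2.2), with exponents
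$$c_n=\frac c{\rho c-\ell_1}=\frac1\rho\big(1+(1+o(1))\ell_1\big).$$
This proves (2). Lemma 4.1 and (3.2) give (3) and the lower bound for $V/(x+1)$.

By (3.2), $U'$ and $U/x$ are $O(|x|^{q-\rho})$ at infinity. So (2.2) gives $x\Omega'/\Omega=-1/c_n+O(|x|^{q-\rho})$, which yields the limits in (1).

Finally, $V'(-1)=1+o(1)$ and $\ell+kU'(-1)=o(1)$. Lemma A.2 shows that $\Omega$ is smooth. ∎

## 5. Finite-codimensional stability of the profiles

Fix a large $n$, so that $c=c_n>1$. Let $\Omega=a\bar\Omega_n$, $U=\int_0^yH\Omega$ and $V=cy+U$. Evaluating the profile equation at $0$ gives $1+kU'(0)=0$. By (2.1), the perturbation $f=W-\Omega$ solves
$$f_s=\mathbf Lf+\mathbf N(f)-\nu(s)\Lambda^\gamma(\Omega+f),\qquad \nu(s)=\nu R^{-\gamma}e^{-(1-c\gamma)s},$$
where
$$\mathbf Lf=-Vf'-(1+kU')f-k\Omega Hf-\Omega'\!\int_0^y\!Hf,\qquad \mathbf N(f)=-f'\!\int_0^y\!Hf-kfHf .$$

### 5.1. Choice of weights and linear estimates

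Fix $-1<\alpha<2/c-1$. Let $\mathcal X_m$ be the space of $f$ with $\langle y\rangle^if^{(i)}\in L^2(\langle y\rangle^\alpha)$ for $i\le m$. The Hilbert transform is bounded on $\mathcal X_m$. For $m\ge1$ this space is an algebra of functions vanishing at infinity, and $C_c^\infty$ is dense in it. We have $\Omega\in\mathcal X_1$, and the profile equation gives $\Omega\in\mathcal X_m$ for all $m$ by induction.

Let $\varpi_i=\langle y\rangle^{\alpha+2i}e^{g}$, with $g$ smooth and constant near $0$ and near $\pm\infty$. In this section $\|f\|_m^2=\int f^2\varpi_0+|f^{(m)}|^2\varpi_m$, which is an equivalent norm on $\mathcal X_m$. For $m=1,2$,
$$\langle\mathbf Lf,f\rangle_m=\int d_0f^2\varpi_0+d_m|f^{(m)}|^2\varpi_m+(\text{a compact quadratic form}),$$
$$d_i=-1-kU'+\big(\tfrac12-i\big)V'+\frac{V\varpi_i'}{2\varpi_i}.$$
Indeed, the terms of lower order have coefficients that decay relative to the weights, so they are compact. In the remaining term $\int\varpi_m\Omega f^{(m)}Hf^{(m)}$, we may truncate $\Omega$ at a small cost in norm. The term then becomes a commutator with a Hilbert–Schmidt kernel.

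We have $d_i(\pm\infty)=-1+c(1+\alpha)/2<0$. For $i\ge1$ we also have $d_i(0)=(\frac12-i)V'(0)<0$. Since $V/y>0$, we can let $g$ decrease fast enough in $|y|$ that $d_1,d_2\le-\eta_0<0$ everywhere, and $d_0\le-\eta_0$ outside a compact set. Thus there are compact operators $\mathbf K_m$ on $\mathcal X_m$ with
$$\langle(\mathbf L-\mathbf K_m)f,f\rangle_m\le-\eta_0\|f\|_m^2,\qquad m=1,2.\tag{5.1}$$

The operator $\mathbf L$ is a bounded perturbation of $-V\partial_y$, so it generates a $C_0$ semigroup on $\mathcal X_1$. Compact perturbations preserve the essential growth bound, so that bound is at most $-\eta_0$. The spectrum in any half-plane strictly to its right has a finite-rank Riesz projection [EN, IV.2.11–12].

We can therefore choose $0<\eta<\min(\eta_0/2,1-c\gamma)$, numbers $\eta_-<\eta<\eta_+$, a finite-rank projection $\Pi$ commuting with $\mathbf L$, and a Euclidean norm $|\cdot|$ on its range, such that
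$$\|e^{s\mathbf L}(I-\Pi)\|\lesssim e^{-\eta_+s},\qquad \langle\mathbf Lz,z\rangle\ge-\eta_-|z|^2\quad(z\in\operatorname{Ran}\Pi).\tag{5.2}$$

### 5.2. Nonlinear estimates and finite-dimensional shooting

The algebra property and one integration by parts give $\|\mathbf N(f)\|_1\lesssim\|f\|_2^2$ and $\langle\mathbf N(f),f\rangle_2\lesssim\|f\|_2^3$. Since $\gamma<1$, we also have
$$\|\Lambda^\gamma f\|_m\lesssim\|f\|_{m+1},\qquad \langle\Lambda^\gamma f,f\rangle_2\ge-C\|f\|_2^2 .$$
To see this, split the kernel of $\Lambda^\gamma$ using $\chi$. The near part $\Lambda_0$ satisfies $2F\Lambda_0F\ge\Lambda_0(F^2)$ and $|\Lambda_0\varpi_i|\lesssim\varpi_i$. The far part is a constant plus a convolution with some $G\in S^{-1-\gamma}$. It is bounded on $\mathcal X_m$ by the weighted maximal inequality and the identity $y(G*f)'=G*(yf')+(yG)'*f$.

By compactness, $\|\mathbf K_2f\|_2\le\epsilon\|f\|_2+C_\epsilon\|f\|_1$ for every $\epsilon>0$. So, while $\|f\|_2\le1$, (5.1) gives
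$$\frac12\frac d{ds}\|f\|_2^2\le-\frac34\eta_0\|f\|_2^2+C\|f\|_1^2+C\|f\|_2^3+C\nu(s)\|f\|_2.\tag{5.3}$$
The same estimates in higher norms give the usual local theory. Smooth solutions depend continuously on the data and persist while $\|f\|_2$ stays bounded.

*Proof of Theorem 1.2.* By density, $\Pi$ has a linear right inverse $\mathbf J:\operatorname{Ran}\Pi\to C_c^\infty$. Let $d>0$ be small. Choose $R$ with $\nu(0)\le d^2$. Choose $\xi$ with $\Omega+\xi\in C_c^\infty$ and $\|\xi\|_2\le d$. For $z\in\operatorname{Ran}\Pi$ with $|z|\le d$, take
$$f(0)=\xi+\mathbf J(z-\Pi\xi).$$

Suppose that $|\Pi f|\le de^{-\eta s}$ and $\|f\|_2\le d^{2/3}e^{-\eta s}$ on an interval $[0,s_1]$. The nonlinear and dissipative terms are then $O(d^{4/3}e^{-\eta s})$ in $\mathcal X_1$. Duhamel's formula and (5.2) give $\|f\|_1\lesssim de^{-\eta s}$. Then (5.3) gives $\|f\|_2\lesssim de^{-\eta s}$. So only the first bound can become an equality. When it does,
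$$\frac d{ds}\big(e^{2\eta s}|\Pi f|^2\big)\ge2(\eta-\eta_-)d^2-Cd^{7/3}>0 .$$

If this happened for every $z$, the exit time $s(z)$ would be continuous. The map $z\mapsto e^{\eta s(z)}\Pi f(s(z))$ would retract the ball onto its boundary, which is impossible. Hence $\|f\|_2\lesssim e^{-\eta s}$ for some $z$ and all $s\ge0$. Since $\mathcal X_2\subset W^{1,\infty}$, the theorem follows. ∎

## Appendix A. Auxiliary lemmas

**Lemma A.1.** *Let $-\sigma<m<\rho$.*

(a) *If $\phi\in S^m$, then $K_1\phi\in S^m$ and $K_1\phi=K_0(\chi\phi)+S^{\max(m,0)-\sigma}$.*

(b) *Let $f\in S^m$ vanish near $0$. Suppose that $(I+K_0)f=\operatorname{sgn}(x)^n\operatorname{Re}(A|x|^{s-\sigma})+S^{m'}$, where $m'>-\sigma$, $0<\operatorname{Re}s<1$ and $s\notin\mathbb R$. Then, for some $B\in\mathbb R$,*
$$f=\operatorname{sgn}(x)^n\operatorname{Re}\frac{A|x|^{s-\sigma}}{J_{(-1)^n}(s)}+B\operatorname{sgn}(x)|x|^{\rho-\sigma}+S^{m'}.$$

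(c) *If $\phi$ is smooth, $x\phi'\in S^m$ and $m<0$, then $x(K_1\phi)'\in S^m$.*

*Proof.* A function vanishing near $0$ lies in $S^m$ exactly when its Mellin transform is holomorphic for $\operatorname{Re}p>m+\sigma$ and decreases rapidly on closed vertical strips there. So $K_0$ preserves the order $m$ at infinity. For (b), divide by $J_\pm$ and shift the contour, collecting the residues at $s$, $\bar s$ and $\rho$.

For (a), use $w/w_0,\,v_0/v=1+S^{-\sigma}$, and note that $\int_0^xHf\in S^0$ for $f\in C_c^\infty$. For (c), apply (a) to $\phi\in S^0$ and use that $x\partial_x$ commutes with $K_0$. ∎

**Lemma A.2.** *Let $\Omega$ solve (2.2), with $\Omega'\in L^2$ and $\Omega\in L^p$ for some $1<p<\infty$. Suppose that $V=cx+U$ vanishes only at $-1$. Put $\lambda=V'(-1)$ and $\beta=\lambda+\ell+kU'(-1)$. If $\beta>\lambda/2>0$, then $\Omega\in C^\infty$.*

*Proof.* Suppose $\Omega\in H^m_{\rm loc}$ with $m\ge1$. The equation gives $\Omega\in H^{m+1}_{\rm loc}$ away from $-1$. The derivative $f=\Omega'$ solves
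$$Vf'+(V'+\ell+kU')f+k\Omega Hf=0 .$$
Let $F(z)=\theta(z)f(-1+\epsilon z)$, with a cutoff $\theta$ equal to $1$ near $0$. Then
$$\mathcal PF+(b_1z\partial_z+b_2+b_3H)F\in H^m(\mathbb R),\qquad \mathcal P=\lambda z\partial_z+\beta+k\Omega(-1)H,$$
where $\|b_i\|_{H^m}=O(\epsilon^{1/2})$.

The semigroup $e^{-t\mathcal P}F=e^{-\beta t}e^{-tk\Omega(-1)H}F(e^{-\lambda t}\,\cdot)$ has norm at most $e^{-(\beta-\lambda/2)t}$ on $L^2$ and on $H^m$. So $\mathcal P^{-1}$ and $z\partial_z\mathcal P^{-1}$ are bounded on both spaces. For small $\epsilon$ the Neumann series converges in both. Hence $F\in H^m$, and $\Omega\in H^{m+1}_{\rm loc}$. ∎

## Appendix B. Proofs of the traveling wave properties

*Proof of Proposition 2.1. Existence.* Let $\mathsf L(t)=\log\big|\frac{1+t}{1-t}\big|$. For a probability measure $\mathsf p$ on $[0,\infty]$, define an even function $v$ by
$$v(0)=1,\qquad v'(x)=\int y\,\mathsf L(x/y)\,d\mathsf p(y)\quad(x>0).$$
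The integrand is $0$ at $y=0$ and $2x$ at $y=\infty$. Put $m(\mathsf p)=\int\min(y,1)\,d\mathsf p$. If $m(\mathsf p)>0$, let $\tilde{\mathsf p}$ be the probability measure proportional to $v'v^{-k-1}dy/y$.

The map $\mathsf p\mapsto\tilde{\mathsf p}$ is weakly continuous. Indeed, $y\mapsto y\mathsf L(x/y)/x$ is continuous from $[0,\infty]$ to $L^1_{\rm loc}[0,\infty)$, and $\int_L^\infty v'v^{-k-1}dy/y\le1/(kL)$.

Write $m=m(\mathsf p)$. Then $\int_0^1v'\,dy/y\lesssim m$. By Jensen's inequality, $v(1)-1\gtrsim m^2\log(e^2/m)$. Hence
$$m(\tilde{\mathsf p})\ge\frac{\int_0^1v'v^{-k-1}dy}{\int_0^1v'v^{-k-1}dy/y}\gtrsim m\log(e^2/m).$$
So the compact convex set $\{m\ge\epsilon\}$ is invariant for small $\epsilon$. The Schauder–Tychonoff theorem gives a fixed point. After a dilation, with $w=w_0v_0^kv^{-k}$,
$$v'(x)=\frac1\pi\int_0^\infty\mathsf L(x/y)\,(-w'(y))\,dy>0 .$$

Integrating over $[L,2L]$ and keeping only $y\in[L,2L]$ gives $v(2L)^{k+1}\gtrsim L$. Thus $w\lesssim\langle x\rangle^{-\rho}$, and the formula says $v'=Hw$. Then
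$$v=1+\frac1\pi\int_0^\infty\log|1-x^2/y^2|\,w\,dy\lesssim\langle x\rangle^\sigma .$$
Local regularity for $H$, applied to $v$ and to its rescalings $L^{-\sigma}v(L\,\cdot)$, gives $|v^{(i)}|\lesssim\langle x\rangle^{\sigma-i}$ for all $i$.

*Convergence at infinity.* Let $\varrho=v/v_0$ and $f=w-w_0$. For $x>0$ and a constant $C>0$,
$$x^{1-2\sigma}f\,Hf=C(\varrho^{-k}-1)\Big(\varrho'+\sigma\frac{\varrho-1}x\Big).$$
Apply (2.4) to $f1_{1<|x|<L}$. Since $|f|\lesssim|x|^{-\rho}$, the truncation changes the integral over $(1,L)$ by $O(1)$. The term with $\varrho'$ is a bounded exact derivative. It follows that $\int_1^\infty(\varrho-1)^2dx/x<\infty$. As $x\varrho'$ is bounded, $\varrho\to1$.

*Expansion.* Let $\phi=\chi(w/w_0-1)$. Then $k(\varrho-1)=K_0\phi+F$, where
$$F=(C_1\log|x|+C_2)|x|^{-\sigma}+S^{-2-\sigma}.$$
For $|x|\ge1$ we have $\phi=-k(\varrho-1)(1+e)$ with $e=O(\varrho-1)$. Hence
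$$(I+K_0)\phi=-F-e\,(K_0\phi+F)\qquad(|x|\ge1).\tag{B.1}$$

On even functions, $I+K_0$ is invertible in every $L^2_m$ with $-\sigma<m<\rho$. For large $L$, the operator $e1_{|x|>L}K_0$ is small both on such a space and on $L^2_{\rho/2}$, which contains $\phi$. A Neumann series gives $\phi\in L^2_m$ for all $m>-\sigma$. Interpolation with the derivative bounds gives $\phi\in S^{-\sigma}$.

The last term of (B.1) is now in $S^{-2\sigma}$. Take Mellin transforms and shift the contour. The double pole of $\hat F$ at $0$ is cancelled by that of $J_+$, so
$$\phi=\operatorname{Re}(A|x|^{i\mu-\sigma})+S^{-2\sigma}.$$
This gives the first formula in (2.5), with $A_0=(i\mu-\sigma)A$.

It also gives $\int_0^xf=\operatorname{Re}(C'x^{i\mu})+P_0+S^{-\sigma}$ for $x>0$, with a constant $P_0$. Consequently $v-v_0=\frac2\pi P_0\log x+O(1)$. But $v-v_0$ is bounded, by the expansion of $\phi$. So $P_0=0$. Since $\Gamma=xf-\sigma\int_0^xf$, the second formula follows.

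If $A=0$, each further contour shift doubles the decay rate of $\phi$, as long as $\operatorname{Re}p>-1$. So $\phi\in S^{-1-\sigma}$, which gives the last assertion. ∎

## References

[AL] M. Ahrend, E. Lenzmann, *Uniqueness for the nonlocal Liouville equation in $\mathbb R$*, J. Funct. Anal. 283 (2022).

[B] P. Bizoń, *Equivariant self-similar wave maps from Minkowski spacetime into 3-sphere*, Comm. Math. Phys. 215 (2000).

[CCF] A. Córdoba, D. Córdoba, M. A. Fontelos, *Formation of singularities for a transport equation with nonlocal velocity*, Ann. of Math. 162 (2005).

[CH] J. Chen, T. Y. Hou, *Stable nearly self-similar blowup of the 2D Boussinesq and 3D Euler equations with smooth data I*, arXiv:2210.07191.

[CLM] P. Constantin, P. D. Lax, A. Majda, *A simple one-dimensional model for the three-dimensional vorticity equation*, Comm. Pure Appl. Math. 38 (1985).

[CRS] C. Collot, P. Raphaël, J. Szeftel, *On the stability of type I blow up for the energy super critical heat equation*, Mem. Amer. Math. Soc. 260 (2019).

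[E] T. M. Elgindi, *Finite-time singularity formation for $C^{1,\alpha}$ solutions to the incompressible Euler equations on $\mathbb R^3$*, Ann. of Math. 194 (2021).

[EF] J. Eggers, M. A. Fontelos, *Selection of singular solutions in non-local transport equations*, Nonlinearity 33 (2020).

[EJ] T. M. Elgindi, I.-J. Jeong, *On the effects of advection and vortex stretching*, Arch. Ration. Mech. Anal. 235 (2020).

[EN] K.-J. Engel, R. Nagel, *One-Parameter Semigroups for Linear Evolution Equations*, Springer, 2000.

[FLS] R. L. Frank, E. Lenzmann, L. Silvestre, *Uniqueness of radial solutions for the fractional Laplacian*, Comm. Pure Appl. Math. 69 (2016).

[HL] D. Huang, X. Li, *Asymptotically self-similar finite-time blowups of the generalized Constantin–Lax–Majda model and the 1D Hou–Luo model*, arXiv:2611.37084.

[HQS] T. Y. Hou, X. Qin, P. Song, arXiv:2611.36100, arXiv:2611.36518 and arXiv:2611.36523.

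[HQWW] D. Huang, X. Qin, X. Wang, D. Wei, *Self-similar finite-time blowups with smooth profiles of the generalized Constantin–Lax–Majda model*, Arch. Ration. Mech. Anal. 248 (2024).

[HTW1] D. Huang, J. Tong, D. Wei, *On self-similar finite-time blowups of the De Gregorio model on the real line*, Comm. Math. Phys. 402 (2023).

[HTW2] D. Huang, J. Tong, X. Wang, *Self-similar finite-time blowups with singular profiles of the generalized Constantin–Lax–Majda model: theoretical and numerical investigations*, Nonlinearity 39 (2026).

[L] L. A. Lepin, *Self-similar solutions of a semilinear heat equation*, Mat. Model. 2 (1990).

[OSW] H. Okamoto, T. Sakajo, M. Wunsch, *On a generalization of the Constantin–Lax–Majda equation*, Nonlinearity 21 (2008).

[W1] Y. Wang et al., *Discovery of unstable singularities*, arXiv:2509.14185.

[W2] Y. Wang, T. Léger, C.-Y. Lai, T. Buckmaster, *Resolving sharp gradients of unstable singularities to machine precision via neural networks*, arXiv:2511.22819.
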